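\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rqu}[thm]{Remark}

\begin{document}

\title[Heights over $S$-division fields]{Polynomial height bounds over the $S$-division fields of an elliptic curve}
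\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field, $\Gamma$ a finitely generated group of algebraic points of $E$, and $S$ a finite set of primes. We prove that the N\'eron--Tate height of a point outside the saturation of $\Gamma$ is bounded below by a fixed negative power of its degree over the field of $S$-division points of $\Gamma$. This gives the degree one form of R\'emond's conjecture for these division groups, with no hypothesis on $E$, $\Gamma$ or the primes in $S$. For curves over $\Q$ the exponent is $2+\varepsilon$, and all torsion points may be added to the field.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main result}
Let $E$ be an elliptic curve over a number field $K$, with N\'eron--Tate height $\hh$. Given a subgroup $\Gamma\subset E(\Kb)$ and a set $S$ of primes, let $\Gamma_{\dv,S}$ be the group of points $P$ such that $nP\in\Gamma$ for some $n\geq1$ with all its prime factors in $S$. We write $\Gamma_\dv$ when $S$ consists of all primes, and we put $\Gamma_\sat=(\End(E)\cdot\Gamma)_\dv$. Thus $\Gamma_\sat=\Gamma_\dv$ if $E$ has no complex multiplication (CM). Following R\'emond, set
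\[
\hh_\Gamma(P)=\inf_{\gamma\in\Gamma_\sat}\hh(P-\gamma)\leq \hh(P).
\]
The following statement is part of \cite[Conjecture 3.4]{Remond}.

\begin{conj}\label{conj}
Let $\Gamma'\subset E(\Kb)$ be a subgroup of finite rank, and let $L=K(\Gamma')$.
\begin{enumerate}[(i)]
\item (weak form) For every $\varepsilon>0$ there is $c>0$ such that $\hh(P)\geq c\,[L(P):L]^{-1-\varepsilon}$ for all $P\in E(\Kb)\setminus\Gamma'_\sat$.
\item (degree one form) There is $c>0$ such that $\hh(P)\geq c$ for all $P\in E(L)\setminus\Gamma'_\sat$.
\end{enumerate}
\end{conj}

For a finite place $v$ of $K$, let $K^{ur,v}$ be the largest extension of $K$ unramified at all places above $v$. Apart from Northcott's theorem, the results on curves without CM closest to ours are the following two.
\begin{itemize}
\item Habegger \cite{Habegger} proved (ii) for $K=\Q$ and $\Gamma'=E_\tors$. See also \cite{Sahu}.
\item Plessis \cite{Plessis} proved that $\hh$ is bounded below on $E(K^{ur,v}(\Gamma_{\dv,S}))\setminus\Gamma_\dv$ when $E$ has split multiplicative reduction at $v\mid p$, $\zeta_p\in K$, $\Gamma\subset E(K)$ is torsion-free, and $S$ is a finite set of sufficiently large primes. (The finiteness of $S$ appears in the precise statement, in Section 4 of that paper.)
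\end{itemize}
For $\mathbb{G}_m$, analogues of the second result are due to Amoroso \cite{Amoroso} and, most recently, to Conti, Del Corso, Plessis and Terracini \cite{CDPT}. All these theorems concern points of relative degree one. Checcoli and Dill \cite{CD} established a group-theoretic consequence of (ii) in general.

We remove the restrictions on $\Gamma$, on the primes in $S$ and on the curve, and we treat points of every relative degree.

\begin{thm}\label{main}
Let $\Gamma\subset E(\Kb)$ be a finitely generated subgroup, and let $S$ be any finite set of primes. Let $F$ and $\kappa$ be as in one of the following cases:
\begin{enumerate}[(a)]
\item $E$ is arbitrary, $F=K$ and $\kappa=6$;
\item $E$ has potentially multiplicative reduction at a finite place $v$, $F=K^{ur,v}$ and $\kappa=3$;
\item $E$ has potentially supersingular reduction at a finite place $v$, $F=K(E_\tors)$ and $\kappa=2$.
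\end{enumerate}
Put $L=F(\Gamma_{\dv,S})$. Then for every $\varepsilon>0$ there is $c>0$ such that
\[
\hh(P)\geq\hh_\Gamma(P)\geq \frac{c}{[L(P):L]^{\kappa+\varepsilon}}\qquad\text{for all } P\in E(\Kb)\setminus\Gamma_\sat .
\]
\end{thm}

A curve has a place as in (c) if it has CM or, by Elkies \cite{Elkies}, if it is defined over a number field with a real embedding. Taking $P\in E(L)$, we obtain the following.

\begin{cor}
For $\Gamma$ and $S$ as above, the degree one form of Conjecture \ref{conj} holds for $\Gamma'=\Gamma_{\dv,S}$ on every elliptic curve. It holds for $\Gamma'=E_\tors+\Gamma_{\dv,S}$ if $E$ has CM or is defined over a number field with a real embedding, for instance over $\Q$.
\end{cor}

\begin{rqu}
$a)$ Case (b) in relative degree one contains the theorem of Plessis. Case (c) in relative degree one contains the quoted theorem of Habegger.

$b)$ Conjecture \ref{conj} is not proved here. Our constants depend on $S$, so infinite sets $S$ are not covered. Also, $\kappa$ is larger than the conjectured value $1$. For a general curve, that value is unknown already when $L=K$. For CM curves and finite $\Gamma$ it was reached by Ratazzi \cite{Ratazzi}.

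$c)$ The exponent $6$ is twice the exponent in Masser's bound \cite{Masser} for the elliptic Lehmer problem. Our proof shows that any exponent $\theta\geq1$ in that problem for $E$ gives $\kappa=2\theta$ in case (a).
\end{rqu}

\subsection{Sketch of the proof of Theorem \ref{main}}
Put $D=[L(P):L]$. For each $\ell\in S$ we attach to $P$ a \emph{level}: the first layer of the $\ell$-division tower over which the set of $L$-conjugates of $P$ is defined modulo torsion.

\textbf{Step 1} (Proposition \ref{twist}). The torsion ambiguity is a cocycle. We show that a small multiple of it extends to the layers just below the level. Twisting the Galois action by this extension gives an orbit whose points are distinct modulo torsion. This step uses no information on the reduction of $E$.

\textbf{Step 2} (Theorem \ref{dichotomy}). If a level is large compared with $\log\log 3D$, then inertia forces this orbit, or a set of its differences, to cluster at a positive proportion of places. This yields a lower bound for the height.

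\textbf{Step 3} (Proposition \ref{bounded} and the end of Section \ref{sec:proof}). If all levels are small, a small multiple of $P$ has degree about $D$ over $F$ after translation by $\Gamma_\sat$. We conclude with lower bounds over $F$.

Several tools are borrowed. Sen's theorem was brought to height problems by Conti and Terracini \cite{CT}, and it is also the basis of \cite{CDPT}. Improving a congruence by multiplying by a prime power, and spreading it over many places by means of a small conjugacy class, are devices found in \cite{ADZ,Habegger}. The use of inertia at a multiplicative place comes from \cite{Baker,Plessis}. Lemma \ref{atom} follows Hindry and Silverman \cite{HS}, and Lemma \ref{frob} adapts an argument of Mello \cite{Mello}.

\section{Preliminaries}
Write $G=\Gal(\Kb/K)$, and $G_M=\Gal(\Kb/M)$ for $K\subset M\subset\Kb$. Measures and integrals on $G$ refer to the Haar probability measure. For each finite place $v$, above a prime $\ell$ say, we fix an embedding $\Kb\subset\overline{K_v}$ and normalise $|\ell|_v=1/\ell$. Let $e_v$ be the ramification index of $K_v/\Q_\ell$, let $I_v\subset G$ be the inertia group, and let $I_v^u$ be its ramification subgroups in the upper numbering. The letters $c,C$ denote positive constants that depend only on $E,K,F,\Gamma,S$ and may change from line to line.

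\subsection{Algebraic number theory}
Let $M$ be a finite extension of the maximal unramified extension $K_v^{ur}$ of $K_v$, with uniformiser $\pi$. For a $K_v^{ur}$-embedding $\tau:M\to\overline{K_v}$, put $\omega_\tau=\mathrm{ord}(\tau\pi/\pi-1)\in[0,\infty]$, where $\mathrm{ord}(K_v^*)=\Z$. The powers of $\pi$ give an orthogonal basis of $M$ over $K_v^{ur}$, so
\begin{equation}\label{close}
\mathrm{ord}(\tau x/x-1)\geq\omega_\tau\qquad(x\in M^*).
\end{equation}
Put $\Phi(x)=\sum_\tau\min(\omega_\tau,x)$, and let $\Omega(u)$ be the orbit of the inclusion $M\subset\overline{K_v}$ under $I_v^u$. Herbrand's theorem, which does not require $M/K_v^{ur}$ to be Galois \cite[Appendice]{Deligne}, states that $\Omega(\Phi(x))=\{\tau:\omega_\tau\geq x\}$ for $x>0$.

\begin{lmm}\label{herbrand}
If $u>1$ and $\#\Omega(u)\geq B\geq1$, then $\sum_{\tau\in\Omega(u-1)}\min(1,B\omega_\tau)\geq B$.
\end{lmm}
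\begin{proof}
Let $\Phi(x_0)=u-1$ and $\Phi(x_1)=u$. If $x_1\geq1/B$, each $\tau\in\Omega(u)$ contributes $1$. Otherwise the sum is at least $B\sum_{\tau\in\Omega(u-1)}\min(x_1,\omega_\tau)\geq B(\Phi(x_1)-\Phi(x_0))=B$.
\end{proof}

Let $H$ be a closed subgroup of $\GL_{r+2}(\Z_\ell)$, and put $\delta=(r+2)^2$. Denote by $H(n)$ the group of elements of $H$ congruent to $1$ modulo $\ell^n$. Then $[H(n-k):H(n)]\leq\ell^{\delta k}$. For $n$ large, $H(n)$ is a uniform group. In particular it has at most $\delta$ topological generators, and $H(n+k)$ is the set of $\ell^k$-th powers of its elements \cite{DDMS}.

\begin{thm}[Sen \cite{Sen}]\label{sen}
Let $v\mid\ell$, let $\rho:G\to\GL_{r+2}(\Z_\ell)$ be continuous, and assume that $J=\rho(I_v)$ is infinite. There is $c_0$ such that $\rho(I_v^{e_vn+c_0})\subset J(n)\subset\rho(I_v^{e_vn-c_0})$ for all large $n$.
\end{thm}

\subsection{Tate curves and local heights}
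From now on $E$ has good or split multiplicative reduction at every finite place. Let $R\in E(\overline{K_v})$.

Suppose that the reduction is good, and let $t$ be the usual parameter of the formal group. If $R\neq O$ reduces to the origin, put $i_v(R)=-\log|t(R)|_v$. If it does not, put $i_v(R)=0$. In both cases put $j_v(R)=0$. On the formal group we have $|t(R-R')|_v=|t(R)-t(R')|_v$.

Suppose that the reduction is multiplicative, with Tate uniformisation $\phi:\overline{K_v}^*/q^\Z\to E(\overline{K_v})$. The homomorphism $r_v(\phi(x))=\log|x|_v/\log|q|_v\in\R/\Z$ is invariant under $I_v$. Put $j_v(R)=-\frac12B_2(r_v(R))\log|q|_v$, where $B_2$ is the periodic second Bernoulli function. If $R=\phi(x)\neq O$ with $|x|_v=1$, put $i_v(R)=-\log|1-x|_v$. If $r_v(R)\neq0$, put $i_v(R)=0$.

In both cases $i_v\geq0$. Let $v\mid\ell$. Multiplication by $\ell$ on a formal group has the shape $\ell f_1(T)+f_2(T^\ell)$, so
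\begin{equation}\label{accel}
i_v(\ell R)\geq f(i_v(R)),\qquad\text{where } f(x)=\min(\ell x,\,x+\log\ell).
\end{equation}
The $a$-th iterate $f^a$ is increasing and concave with $f^a(0)=0$, hence subadditive. By induction, $f^a(x)\geq\min(\ell^ax,\log\ell)$.

\begin{lmm}\label{cluster}
Let $v\mid\ell$, $u>1$, $a\geq0$ and $R\in E(\Kb)$. Assume that $\#(I_v^uR)\geq\ell^a$ and that the points of $I_v^{u-1}R$ are distinct modulo torsion. Then
\[
\sum_{R'\in I_v^{u-1}R,\ R'\neq R}i_v(\ell^a(R'-R))\geq(\ell^a-1)\frac{\log\ell}{e_v}.
\]
\end{lmm}
\begin{proof}
Take $M=K_v^{ur}(R)$. In the multiplicative case, write $R=\phi(x)$ with $x\in M^*$. In the good case, choose $R_0\in E(K_v^{ur})$ with the same reduction as $R$ and put $x=t(R-R_0)$. In either case \eqref{close} gives $i_v(\tau R-R)\geq\omega_\tau(\log\ell)/e_v$. By \eqref{accel}, $i_v(\ell^a(\tau R-R))\geq\min(1,\ell^a\omega_\tau)(\log\ell)/e_v$. Apply Lemma \ref{herbrand} with $B=\ell^a$ and discard the term of the inclusion.
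\end{proof}

\subsection{Equidistribution}
The height extends to a positive definite, $G$-invariant quadratic form $\|\cdot\|^2$ on $V=E(\Kb)\otimes\R$. We write $\bar P$ for the image of $P$ in $V$, and $U_{\bar P}$ for its stabiliser in a subgroup $U\subset G$. We call $P$ \emph{$M$-reduced} if $(G_M)_{\bar P}$ fixes $P$. Equivalently, the conjugates of $P$ over $M$ are distinct modulo torsion.

\begin{lmm}\label{diam}
Let $Y\subset V$ be finite, and let $x,y\in Y$ be at maximal distance. An isometry in $G$ that preserves $Y$ and fixes $y-x$ fixes both $x$ and $y$.
\end{lmm}
\begin{proof}
Let $x',y'$ be the images of $x,y$. As $y'-x'=y-x$, we have $\|y'-x\|^2+\|y-x'\|^2=2\|y-x\|^2+2\|x'-x\|^2$. Maximality forces $x'=x$, and then $y'=y$.
\end{proof}

We use the following consequence of the height--discrepancy inequality of Baker and Petsche \cite[\S1, \S3, \S4]{BP}. It is obtained by translating $X$ so that it contains $O$ and dropping the local discrepancies away from $v$, which are non-negative.

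\begin{thm}\label{bp}
Let $v$ be a finite place of $K$, and let $X\subset E(\Kb)$ have $N\geq2$ elements. Then, with $R,R'$ ranging over $X$ and with $C$ depending only on $E,K,v$,
\[
\int_G\Big(\sum_{R\neq R'}i_v(gR-gR')+\sum_{R,R'}j_v(gR-gR')\Big)dg\leq CN^2\max_{R,R'}\hh(R-R')+CN\log N .
\]
Both sums are non-negative for every $g$.
\end{thm}

\begin{lmm}\label{atom}
Let $v$ be a multiplicative place and $Q$ a non-torsion point. If $r_v(gQ)=0$ for all $g$ in a set of measure at least $\alpha>0$, then $\hh(Q)\geq c\,\alpha^3/\log^2(3/\alpha)$.
\end{lmm}
\begin{proof}
Take $X=\{Q,2Q,\dots,NQ\}$. Since $j_v(O)>0$, Theorem \ref{bp} gives $\alpha N^2\leq CN^4\hh(Q)+CN\log N$. Choose $N=\lceil C'\alpha^{-1}\log(3/\alpha)\rceil$, with $C'$ so large that the last term is at most $\alpha N^2/2$.
\end{proof}

\section{A descent argument}
In Theorem \ref{main} we may enlarge $K$ (replacing $v$ by a place above it), enlarge $S$, and enlarge $\Gamma$ inside $\Gamma_\sat$. Indeed, this enlarges $L$ and does not change $\hh_\Gamma$. We may therefore assume the following, in addition to the hypothesis on the reduction of $E$ made above.
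\begin{itemize}
\item The endomorphisms of $E$ are defined over $K$, and $\Gamma\subset E(K)$ is stable under them. Thus $\Gamma_\sat=\Gamma_\dv$.
\item For $\ell\in S$, all points $P$ with $\ell P\in\Gamma$ are rational over $K$.
\item In case (c), the prime $p$ below $v$ lies in $S$, and the Frobenius endomorphism of the reduction of $E$ at $v$ is multiplication by an integer $\mu$, with $|\mu|\geq 2$.
\end{itemize}
In case (c) we also replace $F$ by $K(E[\ell^\infty]:\ell\notin S)$, which does not change $L$. By semistability, this field is at most tamely ramified above $S$.

Now $\hh_\Gamma(P)$ is the squared distance from $\bar P$ to the subspace $\Gamma\otimes\R$, which $G$ fixes pointwise. Hence, for $m\in\Z$, $\gamma\in\Gamma_\dv$ and $g\in G$,
\begin{equation}\label{hgamma}
\hh_\Gamma(mP-\gamma)=m^2\hh_\Gamma(P),\qquad \hh(gP-P)\leq4\hh_\Gamma(P).
\end{equation}

Let $\ell\in S$. Write $T_\ell$ for the Tate module, $V_\ell=T_\ell\otimes\Q_\ell$ and $W_\ell=V_\ell/T_\ell=E[\ell^\infty]$. Fix generators of $\Gamma$, say $r$ of them, and a compatible system of $\ell$-power division points of each. Let $\kappa_1,\dots,\kappa_r:G\to T_\ell$ be the resulting Kummer cocycles. They define a representation
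\[
\rho_\ell:G\to\GL(T_\ell\oplus\Z_\ell^r),\qquad g\mapsto\begin{pmatrix}g|_{T_\ell}&\kappa_1(g)\cdots\kappa_r(g)\\0&1_r\end{pmatrix},
\]
which cuts out $K(\Gamma_{\dv,\{\ell\}})$ and has pro-$\ell$ image. Put $H_\ell=\rho_\ell(G_F)$. Then
\[
\Gal(L/F)=\prod_{\ell\in S}H_\ell .
\]
Let $U_\ell(n)\subset G_F$ be the preimage of the subgroup $H_\ell(n)$ of the $\ell$-th factor. It is normal in $G$, and $U_\ell(n)/G_L=H_\ell(n)$.

We call $\ell$ \emph{toric} if we are in case (b) and $v\nmid\ell$, and \emph{wild} otherwise. In case (b) put $\mathcal V_\ell=\{v\}$. In the other cases let $\mathcal V_\ell$ be the set of places of $K$ above $\ell$. For $w\in\mathcal V_\ell$ we have $\rho_\ell(I_w)\subset H_\ell$. This is clear in case (b). Otherwise it holds because $\rho_\ell(I_w)$, being pro-$\ell$, is the image of the wild inertia group, which lies in $G_F$.

In the next three lemmas we drop the index $\ell$ from $\rho_\ell$, $H_\ell$ and $W_\ell$. Let $\fh\subset\fg$ be the Lie algebras of $H$ and $\rho(G)$. A bar denotes the image in $\mathfrak{gl}(V_\ell)$. Let $\fu\subset V_\ell^r$ be the kernel of $\fg\to\bar\fg$. For $X\in\fg$, the bracket $[X,\cdot]$ acts on $\fu$ as $\bar X$ does on $V_\ell^r$. By \cite{Serre}, $\bar\fg=\mathfrak{gl}(V_\ell)$ if $E$ has no CM, and $\bar\fg=\End(E)\otimes\Q_\ell$ otherwise.

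\begin{lmm}\label{generate}
We have $\fh=\fg$ if $\ell$ is wild, and $\fh$ is the preimage of $\mathfrak{sl}(V_\ell)$ in $\fg$ if $\ell$ is toric. There is $c_1\geq0$ such that, for all large $n$, $H(n)$ lies in the closed subgroup generated by the $\rho(G)$-conjugates of the groups $\rho(I_w)(n-c_1)$, $w\in\mathcal V_\ell$.
\end{lmm}
\begin{proof}
The conjugates of the Lie algebras of the groups $\rho(I_w)$ span an ideal $\fn$ of $\fg$, and $\fn\subset\fh$.

Let $\ell$ be wild. Without CM, $\bar\fn$ is an ideal of $\mathfrak{gl}(V_\ell)$. It is not contained in $\mathfrak{sl}(V_\ell)$, since the determinant is the cyclotomic character. It does not consist of scalars, since the two Hodge--Tate weights of $V_\ell$ are distinct. So $\bar\fn=\bar\fg$. With CM, the extension $K(W)/K$ is abelian and unramified outside $\ell$, so the finiteness of the class group gives $\bar\fn=\bar\fg$ again. In both cases $1\in\bar\fn$. Hence $\fu=[\fn,\fu]\subset\fn$ and $\fn=\fh=\fg$.

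Let $\ell$ be toric. Then $I_v$ acts on $V_\ell$ through an infinite unipotent group, so $\bar\fn=\mathfrak{sl}(V_\ell)$. Once more $\fu=[\fn,\fu]\subset\fn$. As $F$ contains the roots of unity of $\ell$-power order, $\bar\fh\subset\mathfrak{sl}(V_\ell)$. So $\fn=\fh$ is as stated.

Choose $\tau_1,\dots,\tau_d$ in conjugates of the groups $\rho(I_w)(2)$ whose logarithms form a basis of $\fh$. By the inverse function theorem there is $c_1\geq 0$ such that the products $\tau_1^{x_1}\cdots\tau_d^{x_d}$ with $x_i\in\ell^{n-c_1}\Z_\ell$ cover $H(n)$ for all large $n$.
\end{proof}

All cocycles below are continuous. The next lemma is the heart of the descent. Its point is that the multiplier depends on $k$ but not on $n$.

\begin{lmm}\label{extend}
There is $n_0$ such that, for $k\geq0$ and $n-k\geq n_0$, the group $\ell^{(\delta+1)k}H^1(H(n),W)$ lies in the image of the restriction map from $H^1(H(n-k),W)$.
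\end{lmm}
\begin{proof}
Let $A$ be the Pontryagin dual of $H^1(H(n),W)$. Evaluation at topological generators embeds the group of cocycles in $W^\delta$. So the $\Z_\ell$-module $A$ has at most $2\delta$ generators. Fix $b$ with $\ell^b\geq2\delta$. If $n_0$ is large, every $z\in H(n-k)$ is of the form $y^{\ell^{b+1}}$ with $y\in H$.

Let $\mathcal R=\Z_\ell[y]\subset\End(A)$. Since $H(n)$ acts trivially on $A$, the action of $y$ has $\ell$-power order, and so it is unipotent on $A/\ell A$. By the Cayley--Hamilton theorem, $(y-1)^{2\delta}\in\ell\mathcal R$. Therefore $y^{\ell^b}\in1+\ell\mathcal R$ and $z\in1+\ell^2\mathcal R$.

For $x\in1+\ell^2\mathcal R$, the sum $1+x+\dots+x^{\ell-1}$ is $\ell$ times a unit of $\mathcal R$. Thus $z^{\ell^k}-1$ is $\ell^k(z-1)$ times a unit. But $z^{\ell^k}\in H(n)$, so $\ell^k(z-1)$ kills $A$.

Consequently $\ell^kH^1(H(n),W)$ is fixed by $H(n-k)$. On fixed classes, corestriction followed by restriction is multiplication by $[H(n-k):H(n)]$, which divides $\ell^{\delta k}$.
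\end{proof}

\begin{lmm}\label{kummer}
Let $H'$ be an open subgroup of $H$. There is an integer $m'\geq1$ such that, for every cocycle $\xi:H'\to W$, we can find $\gamma\in\Gamma_{\dv,\{\ell\}}$ with $m'\xi(\sigma)=\sigma\gamma-\gamma$ for all $\sigma\in H'$.
\end{lmm}
\begin{proof}
The group of cocycles embeds in a finite power of $W$, so its maximal divisible subgroup has finite index $m'$. By repeated division by $\ell$, the cocycle $m'\xi$ lifts to a cocycle $\tilde\xi:H'\to V_\ell$. This lift is analytic, and its derivative is a Lie algebra cocycle $\eta:\fh\to V_\ell$. We claim that $\eta(X)=Xx$ for some $x\in V_\ell\oplus\Q_\ell^r$.

By Lemma \ref{generate}, $V_\ell$ is a semisimple $\bar\fh$-module with commutant $\End(E)\otimes\Q_\ell$. The restriction of $\eta$ to $\fu\subset V_\ell^r$ is $\bar\fh$-linear, so it equals $(u_i)\mapsto\sum f_iu_i$ with $f_i\in\End(E)\otimes\Q_\ell$. Since $\Gamma$ is stable under $\End(E)$, each $f_i\circ\kappa_i$ is a linear combination of the $\kappa_j$ up to a coboundary. So we may take $f_i\in\Q_\ell$. After subtracting $X\mapsto X(0,f_1,\dots,f_r)$, the cocycle $\eta$ factors through $\bar\fh$. Finally $H^1(\bar\fh,V_\ell)=0$, because $\bar\fh$ is semisimple or contains $1$. This proves the claim.

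It follows that $\tilde\xi(\sigma)=(\sigma-1)x$ on an open subgroup of $H'$. Restriction to an open subgroup is injective on $H^1(H',V_\ell)$, so the same formula holds on $H'$ after adding an element of $V_\ell$ to $x$. Modulo $T_\ell$, the cocycle $(\sigma-1)x$ has the form $\sigma\gamma-\gamma$, where $\gamma$ is the sum of a point of $W$ and an integral combination of the chosen division points.
\end{proof}

We fix $n_0\geq1$ so large that all the above statements about large $n$ hold for $n\geq n_0$, for every $\ell\in S$ and every $w\in\mathcal V_\ell$.

For the rest of this section, $P$ is an $L$-reduced point and $D=[L(P):L]=\#(G_L\bar P)$. Its \emph{level} $n_\ell$ at $\ell$ is the least $n\geq0$ such that $U_\ell(n)\bar P=G_L\bar P$.

\begin{lmm}\label{cocycle}
For $\ell\in S$, let $H'_\ell$ be a closed subgroup of $H_\ell(n_\ell)$, and let $U\subset G_F$ be the preimage of $\prod H'_\ell$. There are a torsion point $T$ and cocycles $\xi_\ell:H'_\ell\to W_\ell$ such that
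\[
\sigma(P-T)-(P-T)=\sum_{\ell\in S}\xi_\ell(\rho_\ell(\sigma))\qquad(\sigma\in U_{\bar P}).
\]
\end{lmm}
\begin{proof}
We have $U\bar P=G_L\bar P$, so $U_{\bar P}$ maps onto $\prod H'_\ell$. The kernel $(G_L)_{\bar P}$ fixes $P$. Hence $\sigma\mapsto\sigma P-P$ is a cocycle on $\prod H'_\ell$, with values in the torsion points fixed by this kernel. Its part of order prime to $S$ is a coboundary. Its $\ell$-primary part vanishes on the factors other than $H'_\ell$, since these act trivially on $W_\ell$ and have order prime to $\ell$.
\end{proof}

\begin{prop}\label{twist}
Let $\ell\in S$, $n=n_\ell$ and $k\geq0$, and assume that $n-k\geq n_0$. Put $U=U_\ell(n-k)$. There are an integer $1\leq m\leq\ell^{(2\delta+1)k}$, a point $P_1\in mP+E_\tors$ and a cocycle $\xi:U\to W_\ell$ with the following property. For the action
\[
\sigma*R=\sigma R-\xi(\sigma)
\]
of $U$ on $E(\Kb)$, the stabiliser of $P_1$ is $U_{\bar P}$. In particular, the points of $X=U*P_1$ are distinct modulo torsion, and $\#X\leq\ell^{\delta k}D$.
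\end{prop}
\begin{proof}
Apply Lemma \ref{cocycle} with $H'_\ell=H_\ell(n)$ and the other factors trivial, and then apply Lemma \ref{extend}. We get a point $P'\in\ell^{(\delta+1)k}P+E_\tors$ and a cocycle $\xi':U\to W_\ell$ such that $\sigma P'-P'=\xi'(\sigma)$ for $\sigma\in U_\ell(n)_{\bar P}$.

On $U_{\bar P}$, the map $\sigma\mapsto\sigma P'-P'-\xi'(\sigma)$ is a cocycle with torsion values. It vanishes on the normal subgroup $U_\ell(n)_{\bar P}$, whose index $s$ is at most $\ell^{\delta k}$. So $s$ times this cocycle is the coboundary of a torsion point $T'$. Take $P_1=sP'-T'$ and $\xi=s\xi'$. Then $U_{\bar P}$ fixes $P_1$ for the action $*$. Conversely, an element fixing $P_1$ for this action fixes $\bar P$. Finally, $\#X=\#(U\bar P)\leq[U:U_\ell(n)]\,D$.
\end{proof}

\begin{prop}\label{bounded}
Put $B=\prod_{\ell\in S}\ell^{n_\ell}$. There are an integer $1\leq m\leq CB^C$ and $\gamma\in\Gamma_\dv$ such that $mP-\gamma$ is $F$-reduced and has degree at most $CB^CD$ over $F$.
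\end{prop}
\begin{proof}
Apply Lemma \ref{cocycle} with $H'_\ell=H_\ell(\max(n_\ell,n_0))$. The group $U$ then has index $s\leq CB^C$ in $G_F$. Use Lemma \ref{extend} to extend a multiple of each $\xi_\ell$ to $H_\ell(n_0)$, and apply Lemma \ref{kummer} to that group. We obtain $1\leq m_1\leq CB^C$ and $\gamma_1\in\Gamma_\dv$ such that $U_{\bar P}$ fixes $P_1=m_1P-\gamma_1$.

The orbit of $P_1$ under $(G_F)_{\bar P}$ has at most $s$ points, all congruent to $P_1$ modulo torsion. Their sum has the form $mP-\gamma$ with $1\leq m\leq sm_1$ and $\gamma\in\Gamma_\dv$. It is $F$-reduced, and its degree over $F$ is $\#(G_F\bar P)\leq sD$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
We keep the normalisations of the previous section. The main step is the following dichotomy.

\begin{thm}\label{dichotomy}
Let $P$ be $L$-reduced. Put $D=[L(P):L]$ and $\mathcal L=\log3D$. Let $\kappa_0=3$ in case (b), and $\kappa_0=2$ otherwise. At least one of the following holds:
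\begin{enumerate}[(i)]
\item $\hh_\Gamma(P)\geq cD^{-\kappa_0}\mathcal L^{-C}$;
\item there are $1\leq m\leq C\mathcal L^C$ and $\gamma\in\Gamma_\dv$ such that $mP-\gamma$ is $F$-reduced and has degree at most $C\mathcal L^CD$ over $F$.
\end{enumerate}
\end{thm}
\begin{proof}
Fix $\ell\in S$ and write $n=n_\ell$. We shall choose an integer $k\geq c_1+1$, depending only on $\ell$ and $D$, with $\ell^k\leq C\mathcal L$, and prove (i) under the assumption $n\geq n_0+k$. If this assumption fails for every $\ell\in S$, then Proposition \ref{bounded} gives (ii).

So let $n\geq n_0+k$, and let $U,m,P_1,\xi,X$ be as in Proposition \ref{twist}. Let $\mathcal S\subset H_\ell$ be the stabiliser of the set $G_L\bar P$. It contains $H_\ell(n)$ but not $H_\ell(n-1)$. By Lemma \ref{generate}, there are $w\in\mathcal V_\ell$ and $\tau\in\rho_\ell(I_w)(n-1-c_1)$ such that the set
\[
\mathcal G=\{g\in G:\ \rho_\ell(g)^{-1}\tau\rho_\ell(g)\notin\mathcal S\}
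\]
is not empty. The conjugates of $\tau$ fall into at most $\ell^{\delta(c_1+1)}$ classes modulo $H_\ell(n)$. Hence $\mathcal G$ has measure at least $\ell^{-\delta(c_1+1)}$, a constant.

\underline{The toric case.} Here $w=v$, and we take $k=c_1+1$. Lift $\tau$ to an element of $I_v$ that generates a pro-$\ell$ group $\mathcal Z$. Then $\mathcal Z\subset U$.

Let $g\in\mathcal G$, and write $y_g=g^{-1}yg$ for $y\in\mathcal Z$. The group $g^{-1}\mathcal Zg$ does not fix $\bar P$. So there is $\sigma\in\mathcal Z$ such that $\sigma_g$ moves $\bar P$ while $\sigma_g^\ell$ fixes it. Since $r_v$ is $I_v$-invariant, the map
\[
\theta:y\mapsto r_v\big(g(y_g*P_1-P_1)\big)=-r_v\big(g\,\xi(y_g)\big)
\]
is a homomorphism on $\mathcal Z$. Therefore $\ell\theta(\sigma)=\theta(\sigma^\ell)=0$.

We have shown that for each $g\in\mathcal G$ there is $R\in X\setminus\{P_1\}$ with $r_v(g\ell(R-P_1))=0$. As $\#X\leq CD$, a single $R$ works on a set of measure at least $c/D$. The point $\ell(R-P_1)$ is not torsion, and its height is at most $C\hh_\Gamma(P)$ by \eqref{hgamma}. Lemma \ref{atom} gives (i).

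\underline{The wild case.} We take $k=a+c_2$, where the constant $c_2\geq c_1+1$ and the integer $a\geq1$ are specified below. Since $U$ moves $\bar P$, we have $\#X\geq2$. Since $U$ is transitive on $X$, some $R_1\in X$ is such that $\|\bar R_1-\bar P_1\|$ is the diameter of the image of $X$ in $V$. Put $Q=R_1-P_1$.

For $\sigma\in U$ we have $\sigma Q=\sigma*R_1-\sigma*P_1$. By Lemma \ref{diam}, an element of $U$ fixing $\bar Q$ fixes $\bar P_1$ and $\bar R_1$. It then fixes both $\bar P$ and $Q$. So the points of $Y=UQ$ are distinct modulo torsion, and
\begin{equation}\label{sizeY}
N:=\#Y\leq\ell^{2\delta k}D^2,\qquad\hh(Q)\leq4m^2\hh_\Gamma(P).
\end{equation}

Write $\tau=\sigma^{\ell^a}$ with $\sigma\in\rho_\ell(I_w)(n-1-c_1-a)$. Put $u=e_w(n-1-c_1-a)-c_0$. By Theorem \ref{sen}, $\sigma\in\rho_\ell(I_w^u)$. By the same theorem, if $c_2$ is a large enough constant, then $u>1$ and $\rho_\ell(I_w^{u-1})\subset H_\ell(n-k)$. The group $I_w^{u-1}$ is a pro-$\ell$ subgroup of the wild inertia group. So it lies in $G_F$ and acts trivially on the other factors, that is, $I_w^{u-1}\subset U$.

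Let $g\in\mathcal G$. Then $\sigma^{\ell^a}$ moves the set $gG_L\bar P$, so $\#(I_w^ug\bar P)\geq\ell^a$. Hence $\#(I_w^ugQ)\geq\ell^a$. Also $I_w^{u-1}gQ\subset gY$, because $U$ is normal in $G$. Lemma \ref{cluster} now shows that
\[
\int_G\sum_{R'\in Y\setminus\{R\}}i_w\big(g\ell^a(R'-R)\big)\,dg\geq c(\ell^a-1)
\]
for $R=Q$. By right invariance of the Haar measure, this holds for every $R\in Y$. We apply Theorem \ref{bp} to the set $\ell^aY$, divide by $N$, and use \eqref{sizeY}:
\[
N\ell^{2a}\hh(Q)\geq c(\ell^a-1)-C\log\big(\ell^{2\delta(a+c_2)}D^2\big).
\]
These constants do not depend on $a$. Let $a\geq1$ be the least integer for which the right-hand side is at least $1$. Then $\ell^k\leq C\mathcal L$, and \eqref{sizeY} gives (i).
\end{proof}

\begin{rqu}
Outside case (b), we have only used that $F/K$ is Galois and at most tamely ramified above $S$. So Theorem \ref{dichotomy} also applies to $F=K(\Gamma_{\dv,S'})$, where $S'$ is the complement of $S$, and then $L=K(\Gamma_\dv)$. In this sense, what remains of the degree one form concerns the primes outside any given finite set.
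\end{rqu}

We next need lower bounds over $F$. In case (a) we use Masser's theorem \cite{Masser}: a non-torsion point $Q$ of degree $d$ over $K$ satisfies
\begin{equation}\label{masser}
\hh(Q)\geq c\,d^{-3}(\log3d)^{-2}.
\end{equation}
In case (c) we use the next lemma. Over a number field, a bound of this shape is due to Mello \cite{Mello}. His method works over $F$ because Frobenius is central in $\Gal(F/K)$, a fact first exploited in \cite{Habegger}.

\begin{lmm}\label{frob}
In case (c), a non-torsion $F$-reduced point $Q$ of degree $d$ over $F$ satisfies $\hh(Q)\geq c\,d^{-1}\exp(-C\sqrt{\log3d})$.
\end{lmm}
\begin{proof}
Let $\Fr$ be a Frobenius element in the decomposition group at $v$. Let $\varpi$ be a uniformiser of $K_v$, let $\mathsf q$ be the size of the residue field, and put $\lambda=-\log|\varpi|_v$. We first show that, for a non-torsion point $R$ and $b\geq1$,
\begin{equation}\label{frobclose}
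\sum_{R'\in I_vR}i_v(\Fr^{-b}\mu^bR-R')\geq\lambda .
\end{equation}
Choose $R_0\in E(K_v^{ur})$ with the same reduction as $R$. Let $A$ be the minimal polynomial of $x=t(R-R_0)$ over $K_v^{ur}$. The point $\mu^bR_0-\Fr^bR_0$ is defined over $K_v^{ur}$ and reduces to the origin. Moreover $[\mu^b](T)\equiv T^{\mathsf q^b}\pmod\varpi$. Thus $x'=t(\mu^bR-\Fr^bR_0)$ is congruent to $x^{\mathsf q^b}$ modulo $\varpi$, and
\[
(\Fr^bA)(x')\equiv A(x)^{\mathsf q^b}=0\pmod\varpi .
\]
The roots of $\Fr^bA$ are the numbers $t(\Fr^bR'-\Fr^bR_0)$ with $R'\in I_vR$. This proves \eqref{frobclose}.

The element $\Fr$ acts as $\mu$ on the torsion points that generate $F$. So it is central in $\Gal(F/K)$. Also $I_v\subset G_F$. For $s\geq2$ and $0\leq j<s$, put $Z_j=\Fr^{-j}\mu^jG_FQ$. The union $Z$ of these sets consists of $sd$ points distinct modulo torsion, since $Q$ is $F$-reduced and the heights differ for different $j$.

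For $g\in G$ and $j<j'$, the set $gZ_j$ is $I_v$-stable, and $gZ_{j'}=\Fr^{j-j'}\mu^{j'-j}gZ_j$. Let $f$ be as in \eqref{accel} with $\ell=p$. We have $f^s(\lambda)\geq s\lambda$. By \eqref{frobclose} and the subadditivity of $f^s$, every $R\in gZ_{j'}$ satisfies $\sum_{R'\in gZ_j}i_v(p^s(R-R'))\geq s\lambda$. Theorem \ref{bp}, applied to $p^sZ$, therefore gives
\[
\tbinom s2ds\lambda\leq C(sd)^2(p\mu)^{2s}\hh(Q)+Csd\log(sd).
\]
Take $s=\lceil C'\sqrt{\log3d}\,\rceil$, with $C'$ so large that the last term is at most half of the left-hand side.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $P\notin\Gamma_\dv$ and $D=[L(P):L]$. Suppose that the orbit of $P$ under $(G_L)_{\bar P}$ has $s$ points. Their sum is $L$-reduced, lies in $sP+E_\tors$, and has degree $D/s$ over $L$. Since $\kappa\geq2$, the desired bound for this sum implies the one for $P$, by \eqref{hgamma}. So we may assume that $P$ is $L$-reduced.

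As $\kappa\geq\kappa_0$, alternative (i) of Theorem \ref{dichotomy} gives what we want. In alternative (ii), put $P_2=mP-\gamma$ and $d=[F(P_2):F]\leq C\mathcal L^CD$. We have $P_2\notin\Gamma_\dv$ and $\hh_\Gamma(P_2)=m^2\hh_\Gamma(P)$. It suffices to prove that $\hh_\Gamma(P_2)\geq c_\varepsilon d^{-\kappa-\varepsilon}$ for all $\varepsilon>0$. In case (b), put $\nu=\mathrm{ord}(q)$, so that $r_v(\nu R)=0$ for all $R\in E(K_v^{ur})$.

\underline{Case 1: $G$ fixes $\bar P_2$.} Since $P_2$ is $F$-reduced, it lies in $E(F)$. Taking the trace to $K$, we see that $\bar P_2\in E(K)\otimes\R$.

The height is bounded below by a positive constant on $E(F)\setminus E_\tors$. This follows from \eqref{masser} in case (a), from Lemma \ref{atom} applied to the multiples by $\nu$ in case (b), and from Lemma \ref{frob} in case (c). So the image of $E(F)$ in $V$ meets the finite-dimensional space $E(K)\otimes\R$ in a lattice $\Lambda$. The subspace $\Gamma\otimes\R$ is spanned by vectors of $\Lambda$. The points of $\Lambda$ outside this subspace are therefore at distance at least $c$ from it. Thus $\hh_\Gamma(P_2)\geq c$.

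\underline{Case 2: $G$ moves $\bar P_2$.} Choose $g_0\in G$ maximising $\|g_0\bar P_2-\bar P_2\|$, and put $Q=g_0P_2-P_2$. This point is not torsion, and $\hh(Q)\leq4\hh_\Gamma(P_2)$. As $F/K$ is Galois, $g_0P_2$ is $F$-reduced of degree $d$ over $F$. So $Q$ has degree at most $d^2$ over $F$, and it is $F$-reduced by Lemma \ref{diam}. In case (a) we conclude by \eqref{masser}, and in case (c) by Lemma \ref{frob}.

In case (b), let $\mathcal A$ be the set of $g\in G$ such that $I_v$ fixes $gP_2$. Suppose first that $\mathcal A$ has measure at least $3/4$. Then $r_v(g\nu Q)=0$ on $\mathcal A\cap\mathcal Ag_0^{-1}$, which has measure at least $1/2$. Lemma \ref{atom} gives $\hh(Q)\geq c$.

Suppose now that $\mathcal A$ has measure less than $3/4$. Recall that $g^{-1}I_vg\subset G_F$ for all $g$. So for each $g\notin\mathcal A$ there is $R\in G_FP_2\setminus\{P_2\}$ with $r_v(g(R-P_2))=0$. A single $R$ works on a set of measure at least $1/(4d)$. The point $R-P_2$ is not torsion, because $P_2$ is $F$-reduced. Lemma \ref{atom} and \eqref{hgamma} give $\hh_\Gamma(P_2)\geq c\,d^{-3}(\log3d)^{-2}$.
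\end{proof}

\begin{thebibliography}{99}
\bibitem{Amoroso} F. Amoroso, \emph{On a conjecture of G. R\'emond}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 15 (2016), 599--608.
\bibitem{ADZ} F. Amoroso, S. David, U. Zannier, \emph{On fields with property (B)}, Proc. Amer. Math. Soc. 142 (2014), 1893--1910.
\bibitem{Baker} M. Baker, \emph{Lower bounds for the canonical height on elliptic curves over abelian extensions}, Int. Math. Res. Not. 2003, 1571--1589.
\bibitem{BP} M. Baker, C. Petsche, \emph{Global discrepancy and small points on elliptic curves}, Int. Math. Res. Not. 2005, 3791--3834.
\bibitem{CD} S. Checcoli, G. A. Dill, \emph{New evidence for R\'emond's generalisation of Lehmer's conjecture}, arXiv:2506.18776.
\bibitem{CDPT} A. Conti, I. Del Corso, A. Plessis, L. Terracini, \emph{Small points in radical extensions of number fields}, arXiv:2607.29208.
\bibitem{CT} A. Conti, L. Terracini, \emph{Bogomolov property for Galois representations with big local image}, arXiv:2503.14052.
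\bibitem{Deligne} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 119--157.
\bibitem{DDMS} J. Dixon, M. du Sautoy, A. Mann, D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.
\bibitem{Elkies} N. Elkies, \emph{Supersingular primes for elliptic curves over real number fields}, Compositio Math. 72 (1989), 165--172.
\bibitem{Habegger} P. Habegger, \emph{Small height and infinite nonabelian extensions}, Duke Math. J. 162 (2013), 2027--2076.
\bibitem{HS} M. Hindry, J. Silverman, \emph{On Lehmer's conjecture for elliptic curves}, in S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990, 103--116.
\bibitem{Masser} D. Masser, \emph{Counting points of small height on elliptic curves}, Bull. Soc. Math. France 117 (1989), 247--265.
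\bibitem{Mello} J. Mello, \emph{An elliptic Lehmer bound of exponent one at a supersingular prime}, arXiv:2611.32749.
\bibitem{Plessis} A. Plessis, \emph{Location of small points on an elliptic curve by an equidistribution argument}, arXiv:1912.00693.
\bibitem{Ratazzi} N. Ratazzi, \emph{Th\'eor\`eme de Dobrowolski--Laurent pour les extensions ab\'eliennes sur une courbe elliptique \`a multiplication complexe}, Int. Math. Res. Not. 2004, 3121--3152.
\bibitem{Remond} G. R\'emond, \emph{G\'en\'eralisations du probl\`eme de Lehmer et applications \`a la conjecture de Zilber--Pink}, Panor. Synth\`eses 52 (2017), 243--284.
\bibitem{Sahu} S. Sahu, \emph{Points of small heights in certain nonabelian extensions}, arXiv:1806.06587.
\bibitem{Sen} S. Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. 17 (1972), 44--50.
\bibitem{Serre} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972), 259--331.
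\end{thebibliography}

\end{document}
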